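# Exact dynamic distances in unweighted planar graphs in Õ(n^{4/7}) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic online data structure for exact distances in an unweighted undirected plane graph under edge insertions and deletions. Updates take Õ(n^{4/7}) amortized time and queries take Õ(n^{4/7}) time. The previous bound, up to logarithmic factors, was the Õ(n^{2/3}) of Fakcharoenphol and Rao from 2001. We adapt the method that Kociumaka and Seddighin developed for dynamic longest increasing subsequence. The main new tool is a near-linear algorithm for gluing compressed planar distance matrices when shortest paths may cross the seam arbitrarily often.

## 1. Introduction

We maintain an undirected planar graph on n ≥ 3 vertices and answer exact distance queries between arbitrary vertices. Weights are positive integers whose sum is always at most Mn, so M = 3 covers unweighted graphs. We treat two standard update models.

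- **Plane model.** The graph is simple, connected and embedded. An update inserts an edge between two given corners of a face, deletes a non-bridge, or changes a weight.
- **Switching model.** The graph is an arbitrary, possibly disconnected, subgraph of a fixed planar graph. An update switches an edge on or off, or changes a weight.

The notation Õ hides factors polylogarithmic in n.

**Previous results.** Fakcharoenphol and Rao [FR06] obtained Õ(n^{2/3}) time per operation. More generally, update time Õ(U) gives query time Õ(n/√U). Later work [Kle05, INSW11, KMNS17, GK18] improved logarithmic factors and generality. The exponent 2/3 is still listed as the best known by Karczmarz and Włodarczyk [KW26], who recently improved it for reachability.

Das, Probst Gutenberg and Wulff-Nilsen [DPW22] call the distance problem "maybe the most notorious open problem in planar dynamic graph algorithms". They achieve Õ(√n) time if the updates are known in advance or only decrease weights. Approximate distances can be maintained in n^{o(1)} time [FGPP24].

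No better exact bound was known for unweighted undirected graphs. For these, the OMv conjecture gives a lower bound of n^{1/3−o(1)} [AD16]. Abboud, Gawrychowski, Mozes and Weimann [AGMW18] compressed their metrics using unit-Monge matrices. They left open whether this helps dynamic algorithms, and noted that they could not exploit Tiskin's fast unit-Monge product [Tis15] in planar graphs.

**Theorem 1.** Let M ≤ k ≤ √n be positive integers. In both models there is a deterministic online exact distance oracle with

- Õ(Mn) preprocessing time,
- Õ(k²) amortized update time, and
- Õ(k² + n√M / k^{3/2}) worst-case query time.

In particular, for M ≤ n^{1/3}, updates and queries take **Õ(n^{4/7} M^{2/7})** time.

The exponent is therefore below 2/3 whenever M ≤ n^{1/3−ε}. For unweighted graphs and U ≤ n^{4/7}, update time Õ(U) now gives query time Õ(n/U^{3/4}). The theorem does not cover directed graphs, large weights, or insertions that force a change of embedding.

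**Method.** The dynamic LIS algorithm of Kociumaka and Seddighin [KS21] freezes a layering of the input for a block of updates and cuts along thin layers. It represents the slices between them by unit-Monge matrices. Its correctness rests on the fact that a few updates spoil only a few layers. We follow this plan and, as in dynamic string alignment [CKM20], maintain the matrices hierarchically. There are three new obstacles.

1. In an alignment graph, an optimal path needs to cross a cut only once, so gluing is one matrix product. Here it may cross many times. Section 3 handles this.
2. Large faces destroy the unit-Monge property. Section 4 finds cuts with few long edges.
3. A piece may contain parts far from its boundary. Section 5 uses an unspoiled layer to show that these parts do not affect boundary distances.

## 2. Known tools

A matrix A is *Monge* if A(i,j) + A(i′,j′) ≤ A(i,j′) + A(i′,j) for all i < i′ and j < j′. Its *core* lists the nonzero values of A(i,j+1) + A(i+1,j) − A(i,j) − A(i+1,j+1), with their positions. We write ⊗ for the min-plus product.

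**(T1)** [GGK25, extending Tis15] Represent a Monge matrix by its first row, first column and core. The product of two Monge matrices is Monge, and its core is at most twice as large as their cores together. Its representation, with Õ(1)-time entry access, can be computed in time near-linear in the size of their representations.

A *cover* of a vertex set U in a graph is a family of nonnegative Monge matrices, with Õ(1)-time entry access, whose rows and columns are labelled by vertices of U. When the entries are read as edges, they must reproduce the graph's distances on U. The *size* of a cover is its total number of rows and columns.

**(T2)** (FR-Dijkstra [FR06, KMNS17]) A shortest-path tree in a union of covers and ordinary edges can be computed in time near-linear in the total size of the covers plus the number of edges.

**(T3)** [FR06, Kle05, MW10] Suppose U lies on at most two faces of an m-edge connected plane graph. A cover of U of size Õ(|U|) can be built in Õ(m) time.

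**(T4)** [HLT01] Connectivity and a minimum spanning forest of an m-edge graph can be maintained under t updates in Õ(m+t) total time. With fixed tie-breaking, an update changes O(1) forest edges.

**(T5)** (Topology trees [Fre97]) A forest of maximum degree 3 has a hierarchy of *clusters* of depth O(log n), constructible in near-linear time. Each cluster is a subtree with at most three external edges. It is a single node or the union of two adjacent clusters, and each whole tree is a cluster. Inserting or deleting an edge replaces O(log n) clusters in O(log n) time.

## 3. Zipping disc metrics

Draw a connected graph with nonnegative weights in a disc, with some vertices, called *ports*, on the boundary circle. The distances d between the ports form a *disc metric*. Zero distances are allowed. Since crossing paths meet, ports a, b, c, e in cyclic order satisfy

d(a,c) + d(b,e) ≥ max{ d(a,b) + d(c,e), d(a,e) + d(b,c) }.  (1)

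So the matrix between two halves of the ports is Monge when suitably ordered. Recursing on both halves gives a cover of size O(m log m) for m ports.

All our disc metrics are *even*: distances are integers and every sum d(a,b) + d(b,c) + d(c,a) is even. In applications we ensure this by doubling all weights.

**Chords.** We use the circular split decomposition (see [CF98]). *Gap* i lies between ports i and i+1, and its length is d(i,i+1). Between distinct gaps i and j, place

½ [ d(i,j) + d(i+1,j+1) − d(i,j+1) − d(i+1,j) ]

parallel chords. This is a nonnegative integer by (1) and evenness. By telescoping, for a, b, c, e in cyclic order, the number of chords between the arcs ab and ce is

½ [ d(a,c) + d(b,e) − d(a,e) − d(b,c) ].  (2)

In particular, d(a,b) is the number of chords separating a from b. Conversely, every multiset of chords defines an even disc metric: draw the chords as straight segments and take the dual graph of the arrangement.

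We store the distinct chords with their multiplicities. Orthogonal range sums then give Õ(1)-time access to d. Conversely, such access lets us list the chords. Partition the pairs of gaps into O(m) products of intervals, and repeatedly halve those for which (2) is nonzero. Both conversions take time near-linear in the number of ports and distinct chords.

**Width.** Charge a gap of length g the amount min{k, max{g,1}}. A bounded number of *exceptional* gaps may be charged 1 regardless of their length. The total charge is the *width*.

A metric of width s has O(s + s²/k²) distinct chords. Indeed, at most s chords end in non-exceptional gaps of length below k, and only s/k + O(1) other gaps exist. Hence **a metric of width s = Õ(k²) has a representation of size Õ(s).**

We use three operations.

- *Delete* some ports.
- *Join* two discs by a zero-length edge between the last port of one and the first port of the other, concatenating their port lists.
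- *Zip* consecutive ports z₁,…,z_{2q}. This adds a zero-length edge between zᵢ and z_{2q+1−i} for every i, and then deletes z₂,…,z_{2q−1}. Paired ports must be at even distance.

Each operation produces an even disc metric whose width is at most a constant times the total input width. For deletions and joins, an output distance takes O(1) accesses to the inputs. These two operations therefore take Õ(s) time.

**Lemma 2.** A metric of width s = Õ(k²) can be zipped in Õ(s) time.

*Proof.* Let d\* be the result. It suffices to provide Õ(1)-time access to d\*. If q = 1, then

d\*(x,y) = min{ d(x,y), d(x,z₁) + d(z₂,y), d(x,z₂) + d(z₁,y) }.

Now let q > 1, m = 2q and Z = (z₁,…,z_m). Let X be the surviving ports, ordered from z₁ to z_m along the other side of the circle.

*Factoring the metric.* Call a chord *internal* if both its ends lie in the m−1 gaps of Z, and *outgoing* if exactly one does. Let c_j count the internal chords that separate z_j from X. Let p_j count the outgoing chords that end between z₁ and z_j.

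Let E be the metric obtained by removing all internal chords. For x, y ∈ X,

E(x,y) = d(x,y),  E(x,z_j) = d(x,z_j) − c_j,  E(zᵢ,z_j) = |pᵢ − p_j|.

Define a second metric I on the ports z₁,…,z_m, z′_m,…,z′₁. It has all the internal chords. For each outgoing chord ending in the gap z_j z_{j+1}, it also has a chord from that gap to the gap z′_j z′_{j+1}. Thus

I(zᵢ,z_j) = d(zᵢ,z_j),  I(z′ᵢ,z_j) = |pᵢ − p_j| + c_j,  I(z′ᵢ,z′_j) = |pᵢ − p_j|.

Zip Z in I by two recursive calls. First zip the inner ⌊q/2⌋ pairs and delete the two surviving ports of these pairs. Then zip the remaining pairs. Call the result I\*.

The metrics d and I agree on Z. So the zero-length edges produce the same distances ρ on Z in both, and

d\*(x,y) = min{ d(x,y), min_{i,j} [ d(x,zᵢ) + ρ(zᵢ,z_j) + d(z_j,y) ] },

I\*(z′_a,z′_b) = min{ |p_a − p_b|, min_{i,j} [ |p_a − pᵢ| + cᵢ + ρ(zᵢ,z_j) + c_j + |p_j − p_b| ] }.

Put A(x,a) = E(x,z_a). The triangle inequality in E gives

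min_a [ A(x,a) + |p_a − pᵢ| ] + cᵢ = d(x,zᵢ)  and  A(x,a) + |p_a − p_b| + A(y,b) ≥ d(x,y).

Combining these identities,

d\*(x,y) = min{ d(x,y), min_{a,b} [ A(x,a) + I\*(z′_a,z′_b) + A(y,b) ] }.  (3)

*Evaluating (3).* Assume x ≤ y. For a > b, inequality (1) in E gives

A(x,a) + A(y,b) ≥ A(x,b) + A(y,a),  (4)

A(x,a) + A(y,b) ≥ d(x,y) + p_a − p_b.  (5)

By (4), A is Monge and the terms with a > b can be omitted from (3). Define

J(a,b) = I\*(z′_a,z′_b) for a ≤ b,  J(a,b) = p_b − p_a for a > b.

By (5), the terms using the new entries are at least d(x,y). Hence

d\*(x,y) = min{ d(x,y), (A ⊗ J ⊗ Aᵀ)(x,y) }.

We claim that J(a,b) + J(a+1,b+1) ≥ J(a,b+1) + J(a+1,b).

- For a < b, this is (1) in I\*.
- For a = b, it says I\*(z′_a,z′_{a+1}) ≤ p_{a+1} − p_a, which holds because I\* ≤ I.
- For a > b, both sides are equal.

So J with its columns reversed is Monge. So is Aᵀ with its rows and columns reversed. The core entries of A and J correspond to distinct chords of E and I\*, apart from at most m diagonal entries. Two applications of (T1) now give access to d\*.

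*Running time.* In any recursive call, all gaps of Z except the middle one are gaps of the original input, and their lengths have not increased. Let s(Z) be one plus their total original charge.

In I, each primed gap is no longer than its unprimed counterpart, and the two connecting gaps have length zero. Treat the middle gap as exceptional, along with the original exceptional gaps and the primed copies of all these. Then the inputs and outputs of both subcalls have width O(s(Z)), with a bounded number of exceptional gaps.

The nonrecursive work of a call is near-linear in the width of its input. Calls at the same depth use disjoint sets of original gaps, so their values s(Z) sum to O(s). The depth is O(log q). ∎

## 4. Triangulations and divisions

### 4.1 Reduction to flips

A *triangulation* is a connected plane multigraph whose facial walks all have length three. Loops are allowed. A *primitive update* either changes a weight or *flips* an edge shared by two distinct triangles. A flip replaces the edge by the other diagonal, with weight 1.

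**Lemma 3.** In both models we can maintain a triangulation on the same vertices, with positive integer weights of total Õ(Mn), that preserves all finite distances. Each update causes O(log n) primitive updates and Õ(1) amortized extra work.

*Proof.* In the switching model, we may assume that the host graph is connected. Maintain a minimum spanning tree in which on-edges have priority 0 and off-edges have priority 1. Add its off-edges to the graph with weight 1. They are bridges, so finite distances are unchanged. Disconnected pairs are recognized by (T4). Each update changes O(1) edges, and performing insertions first keeps the graph connected. This reduces the switching model to the plane model.

For each facial walk e₀,…,e_r, keep an AVL tree with leaves e₁,…,e_r. Each internal non-root node represents a subwalk. Give it a diagonal that joins the ends of this subwalk and has the same weight. The diagonals triangulate the face and preserve distances. Each edge contributes to O(log n) diagonals, which bounds both the total weight and the effect of a weight change.

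An insertion or deletion takes O(1) splits and concatenations of trees. These change the subtrees of only O(log n) nodes. The old and new triangulations therefore differ within a polygon with O(log n) sides. Passing through a fan, O(log n) flips and weight changes turn one into the other. ∎

### 4.2 Regions and rings

Declare a nonempty set of edges *cut*, and glue the triangles along all other edges. The resulting connected surfaces are *regions*. Each is a sphere with one or more *holes*. A cut edge yields two *boundary sides*, and its endpoints may have several copies, which are *boundary vertices*.

Consider cutting one more edge that has an endpoint on the boundary. This extends a hole, merges two holes, or splits a region with h holes into two regions with h+1 holes in total. Therefore:

> (★) Cutting an edge with a boundary endpoint never increases the maximum number of holes in a region.

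Give the edges lengths ℓ(e) ≥ 1. For a triangle t, let ℓ(t) be the largest length of a side, and define w(t) in the same way for the weights w.

Let δ be the distance from a source set, and let λ > 0 be a *level* that is not a value of δ. An edge or triangle *crosses* λ if it has vertices both below and above λ. We only use levels that no boundary side crosses, and for which the vertices below λ induce a connected graph.

A crossing triangle has exactly two crossing sides. Joining their midpoints gives disjoint simple closed curves. The triangles visited by one curve form a *ring*, and their sides form a connected graph.

Each curve separates the surface into a *near* side, containing all vertices below λ, and a *far* side. Every vertex above λ is on the far side of the curve that its shortest path to the source crosses. The vertices on a far side induce a connected graph.

The *cost* of a level is the sum of ℓ(t) over its crossing triangles. A triangle crosses an interval of levels of length at most ℓ(t), so

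∫ cost(λ) dλ ≤ Σ_t ℓ(t)².  (6)

### 4.3 Dividing a region

The next lemma is a variant of the separators of [LT79, GM90].

**Lemma 4.** Take a triangulated sphere with nonnegative masses on its triangles, and let σ² = Σ ℓ(t)². In near-linear time we can find a connected subgraph Z of length O(σ) such that each face of Z is a single triangle or has at most half the mass.

*Proof.* Take a shortest-path tree from any root. The non-tree edges form a spanning tree of the dual. Let t\* be its centroid by mass. Let Y consist of the sides of t\* and the root paths of its corners. Every face of Y other than t\* has at most half the mass.

Call a curve *heavy* if the triangles entirely on its far side have more than half the mass. If a level has a heavy curve, so does every lower positive level. Find the supremum λ\* of these levels by binary search, taking λ\* = 0 if there are none. By (6), there are levels

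λ₀ ∈ (λ\* − 3σ, λ\* − σ) and λ₁ ∈ (λ\*, λ\* + 2σ)

of cost at most σ, where negative levels have cost zero.

If λ₀ > 0, let Z₀ consist of the sides of the heavy ring at λ₀, and call its far side the *zone*. Otherwise let Z₀ be the root and let the zone be the whole sphere. A vertex is *middle* if it lies in the zone and below λ₁. Let Z consist of

- Z₀,
- the edges of Y with a middle endpoint, and
- the sides of the rings at λ₁ whose curves these edges cross.

Every edge has length at most σ, so Z has length O(σ). Every middle vertex of Y reaches Z₀ along its root path, so Z is connected.

Let f be a face of Z that is not a single triangle. Then f avoids all the chosen curves. If f is outside the zone, or on the far side of a chosen curve at λ₁, it has at most half the mass.

Otherwise, suppose an edge of Y is interior to f, and let v be an endpoint. Then v is in the zone but is not middle, so it is above λ₁. Its root path crosses λ₁ on an edge with a middle endpoint, because λ₁ − λ₀ > σ. So v is on the far side of a chosen curve at λ₁, a contradiction. Hence f lies within a face of Y other than t\*. ∎

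Now give each triangle an *area* a(t) with ℓ(t)² ≤ a(t) ≤ Δ². Write a(R) for the area of a region R and b(R) for its boundary length. A region is *good* if

- its area is at most Δ²,
- its boundary length is O(Δ log n), and
- it has one hole, or two holes at ℓ-distance at most 2Δ.

**Lemma 5.** A region R with at most two holes can be cut, in near-linear time, into good regions of total boundary length Õ(b(R) + a(R)/Δ).

*Proof.* To *split* a region of area a, cap each hole by a cone with spokes of length 1. Apply Lemma 4 and cut the edges of Z that lie in the region. This adds at most c√a to the total boundary length, for a constant c ≥ 3. Since Z is connected, the holes of each part are old holes that Z does not touch, and at most one more.

*Step 1: area.* Split every region of area above Δ², using area as mass. The recursion has depth O(log n). Each depth has at most a(R)/Δ² splits and adds O(a(R)/Δ) boundary length.

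*Step 2: boundary.* Split every region of boundary length b > 4cΔ. The mass of a triangle is the length of its boundary sides. Each part has boundary length at most b/2 + cΔ, and the parts together have at most b + cΔ. The depth is O(log n).

Each split lowers the potential Σ max{b − 2cΔ, 0} by at least cΔ. If two or more parts contribute to the potential, this follows from the bound on the sum. Otherwise it follows from the bound on one part. So this step makes Õ(b(R)/Δ + a(R)/Δ²) splits.

*Step 3: holes.* Split every region with h ≥ 3 holes, placing unit mass on one cone triangle of each hole. A part keeps u ≤ h/2 untouched holes and has at most u+1 holes. So the depth is O(log n), and boundary lengths remain O(Δ log n).

To count the splits, let χ = Σ max{h − 2, 0} over all regions. Initially χ = 0. The parts of any split contribute at most Σ max{u − 1, 0}, where Σ u ≤ h. So a split in Step 1 or 2 raises χ by at most one. A split in Step 3 does not raise χ, because every u is at most h/2. Each depth of Step 3 has at most χ splits. This again gives Õ(b(R)/Δ + a(R)/Δ²) splits.

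*Step 4: distant holes.* Suppose a region of area a has two holes at distance D > 2Δ, joined by a shortest path P. Measure δ from the first hole. For each integer 0 ≤ j < ⌊D/Δ⌋, take the cheapest level in (jΔ, (j+1)Δ). Cut all sides of the ring that P crosses at that level. By (6), this adds O(a/Δ) = O(Δ) boundary length.

The chosen curves are nested between the two holes. Each part other than a single triangle lies between two consecutive rings, counting the old holes as the first and last rings. It is bounded by two connected graphs, so it has at most two holes. If it has two, it separates those graphs, and a subpath of P of length at most 2Δ joins its holes. ∎

## 5. Maintaining one piece

From now on, unless stated otherwise, we use

ℓ(e) = min{ k, max{ w(e), √(Mk) } },  a(t) = k · min{ k², max{ w(t), M } },  Δ = k².  (7)

Since M ≤ k, we have ℓ(t)² ≤ a(t) ≤ k³ ≤ Δ². A good region satisfies

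Σ_t min{ w(t), k² } ≤ k³.  (8)

**Lemma 6.** Let a good region R undergo O(k) operations. Each operation changes a weight, flips an uncut edge, or cuts an edge with a boundary endpoint. For each resulting region, we can maintain a cover of its boundary vertices whose size is near-linear in their number. The total time is Õ(a(R)/k) plus Õ(k²) per operation.

The proof occupies this section. By (★), every resulting region is a disc or an annulus.

### 5.1 An unspoiled layer

Let the *depth* δ(v) be the initial distance of v from the boundary of R, with edge lengths min{w(e), k}. Depths are never updated, and copies of a vertex inherit its depth.

A triangle becomes *touched* when an operation concerns one of its sides. Triangles created by flips are touched too. The touched triangles always occupy the same part of R as O(k) original triangles. The connected components of this closed subset of R are *patches*. An edge that is not a side of a touched triangle is *old*. We have:

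- The depth ranges of the patches have total length O(k²), since depth varies by at most k on an original triangle.
- Every boundary vertex has depth 0 or shares a patch with a vertex of depth 0.

Let L = Ck² for a sufficiently large constant C. A vertex is *deep* if its depth exceeds L. Put w′(e) = 0 if both endpoints of e are deep, and w′(e) = w(e) otherwise.

**Claim 7.** In every current region, every w′-shortest walk between boundary vertices avoids deep vertices. Hence these walks are simple, and w and w′ give the same boundary distances.

*Proof.* Consider the levels ik + ½, for integers i, between 2k² and L/2 in the original region. The vertices below each such level induce a connected graph, because the original holes are within distance 2k². An original triangle crosses at most one of these levels.

Call a level *spoiled* if it is crossed by an original triangle that has been touched or has w(t) > k². By (8), only O(k) levels are spoiled. For large C, at least k are unspoiled. By (8) again, some unspoiled level λ has crossing triangles with Σ w(t) ≤ k².

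The rings at λ are still present, and the sides of each have total weight at most 3k². No patch straddles λ, so all current boundary vertices lie below λ.

Suppose a walk between boundary vertices visits a deep vertex v. It crosses the curve at λ that separates v from the boundary, both before and after v. Between these crossings it passes every level in (λ, L). Outside the depth ranges of the patches, it passes these levels on old edges with a non-deep endpoint. The w′-weight of such an edge is at least its depth difference.

So this subwalk has w′-weight at least L/2 − O(k²) > 3k². Replacing it by a path along the ring shortens the walk. ∎

### 5.2 A forest with short root paths

**Claim 8.** We can maintain a spanning forest F, each tree of which is rooted at its only boundary vertex, so that every root path satisfies Σ min{w′(e), k} = O(k²). Each operation changes O(1) edges of F.

*Proof.* Here we do not distinguish copies of a vertex created by the operations. Form an auxiliary graph with three kinds of edges.

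- Edges from a new root to all boundary vertices have priority −1.
- Sides of touched triangles have priority 0.
- Each old edge of the initial shortest-path forest has priority equal to the depth of its deeper endpoint.

Let F be the minimum spanning tree with the new root removed. An operation changes O(1) auxiliary edges, so (T4) applies.

Contract the edges of priority at most 0. For each resulting class other than the root's, the cheapest outgoing edge is the original parent edge of a vertex of minimum depth. These edges lead to smaller depths, and they form the rest of the minimum spanning tree.

A root path therefore consists of O(k) edges inside patches and of old edges that decrease the depth by exactly min{w(e), k}. The edges inside patches contribute O(k²) to the sum and raise the depth by O(k²) in total. So after the first non-deep vertex, old edges contribute at most L + O(k²). Before that vertex, all edges but the last have w′ = 0. ∎

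### 5.3 The cluster hierarchy

Slitting a region along F preserves its topological type and leaves no interior vertex. So the duals of its uncut edges outside F form a tree if the region is a disc. They form a connected graph with one cycle if it is an annulus. We maintain a spanning forest F\* of these dual graphs by (T4), and its clusters by (T5).

In an annulus, one edge is left over. This edge and the root paths of its endpoints form a simple path between the two holes, called the *seam*.

For a cluster K, glue its triangles along its edges of F\* to obtain a polygon. Then, as long as two consecutive sides are the two sides of one edge of F, glue them. The result is a disc D_K.

Equivalently, regard the two sides of each edge of F as inverse letters, and all other sides as distinct letters. The boundary of D_K is then the cyclic reduction of the polygon's boundary word. For a whole tree of F\*, the disc is the region itself, cut along the seam if it is an annulus.

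We store the boundary word of D_K, omitting the letters of F with w′ = 0. We also store its disc metric under w′, with one port between each two consecutive stored letters. A port thus represents a run of corners at mutual distance zero.

*The width is Õ(k²).* The boundary of K's polygon consists of at most three external edges and at most three contiguous parts of the whole tree's polygon boundary. The latter boundary follows the region's boundary and both sides of the seam, with Euler tours of subtrees of F inserted. A contiguous part therefore reduces to at most two simple paths in F and a portion of the region's boundary and seam. Claim 8 bounds the charges of these paths and of the seam. The region's boundary has charge Õ(k²) initially, and each operation adds O(k).

*Merging takes near-linear time in the width.* Let K be the union of two clusters adjacent across an edge e. Remove e from both boundary words and concatenate them. Cancellation proceeds first outward from the junction and then inward from the two ends. Each stage identifies nested pairs of consecutive ports. So one join, at most two zips and some port deletions produce the metric of D_K. Lemma 2 bounds the time.

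The cancellations can be found from the stored words alone. Between two letters outside F, a reduced word follows a simple path in F. It therefore stays reduced when the zero-weight letters are omitted.

An operation changes the weight or status of O(1) edges. We recompute, from the bottom up, the new clusters and those containing an adjacent triangle. There are O(log n) of them, so this takes Õ(k²) time.

The width of K is also O(Σ_{t∈K} min{w(t), k}) = O(a(K)/k). Building the initial hierarchy therefore takes Õ(a(R)/k) time.

### 5.4 Extracting covers

For a disc, the metric of the top cluster gives a cover directly. For an annulus, the cover must avoid the seam, which may be much longer than the boundary.

To cover distances within one hole, delete the ports of the other hole except the two seam ends. Then zip the two sides of the seam.

For distances between the holes, let the holes have p and q vertices. Glue infinitely many copies of the top disc along the seam to form a strip. Number the vertices on both sides of the strip in the same direction. Let f(a,b) be the distance from vertex a on the first side to vertex b on the second.

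The matrix f is Monge, and f(a+p, b+q) = f(a,b). The corresponding distance in the annulus is min_j f(a, b+jq).

Run (T2) on the disc metric, with zero-length edges identifying the two sides of the seam. This finds a shortest path between the two vertices numbered 0. Its net number of seam crossings gives a multiple b\* of q that minimizes f(0,·) among the multiples of q. Define

g(a,b) = f(a, b+q) − f(a,b) = f(a−p, b) − f(a,b).

By the Monge property, g is nonincreasing in a and nondecreasing in b. Also g(0, b\*−q) ≤ 0 ≤ g(0, b\*). So for 0 ≤ a ≤ p,

- g(a,b) ≤ g(0,b) ≤ 0 when b ≤ b\* − q, and
- g(a,b) ≥ g(p,b) = g(0, b−q) ≥ 0 when b ≥ b\* + q.

Every distance between the holes therefore occurs in the submatrix with 0 ≤ a ≤ p and b\* − q ≤ b ≤ b\* + 2q.

By Claim 7, the paths realizing these annulus distances project to simple paths. They stay within a finite strip of O(n) copies. We use the same submatrix for this finite strip. It is Monge, its entries are at least the annulus distances, and it attains all of them. Its size is O(p+q).

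Only O(1) copies contain its rows and columns. For each run of other copies, we need only the ports on the two end seams. The long sides of the run become two exceptional gaps. So repeated doubling computes the finite strip with O(log n) joins and zips, each of width proportional to that of the top disc.

An operation affects O(1) regions, so recomputing their covers takes Õ(k²) time. This proves Lemma 6. ∎

## 6. Proof of Theorem 1

By Lemma 3, it suffices to support primitive updates on a triangulation of total weight Õ(Mn). Its total area under (7) is Õ(kMn).

**Construction.** Cut one edge and apply Lemma 5 with the parameters (7). Call the resulting good regions *pieces*, and build the structure of Lemma 6 for each. Their total boundary length is Õ(Mn/k). Later cuts may split a piece into several *coarse regions*.

Divide each piece again into *fine regions*, using Lemma 5 with unit lengths, unit areas and Δ = k. A piece has at most k³ triangles and Õ(k²) boundary sides. So its fine regions have at most k² triangles each, and Õ(k²) boundary sides in total. Build a cover of each fine region's boundary by (T3). The whole construction takes Õ(Mn) time.

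**Updates.** Apply the following rule to both the coarse and the fine division.

- A weight change, or a flip of an uncut edge, is performed in the regions containing that edge.
- To flip a cut edge, first cut all sides of its two triangles. Discard these two one-triangle regions, and add the two new triangles as separate regions. In the coarse division they become new pieces.

Every newly cut side has a boundary endpoint. By (★), all regions keep at most two holes. The fine division continues to refine the coarse one.

An update causes O(1) operations of Lemma 6. It also changes O(1) fine regions, whose covers we rebuild by (T3). Both tasks cost Õ(k²). The coarse boundary length grows by O(k), and the number of fine boundary sides grows by O(1).

**Rebuilding.** After k updates have affected a piece, its regions have total area O(k⁴) and total boundary length Õ(k²). Apply Lemma 5 to each of them, and build new pieces and their fine divisions. This takes Õ(k³) time and produces boundary length Õ(k²). Per update, that is Õ(k²) time and Õ(k) boundary length.

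After every ⌈Mn/k²⌉ updates, rebuild everything. This also costs Õ(k²) per update, and it keeps the total coarse boundary length at Õ(Mn/k). Every side has length at least √(Mk). So the number of coarse boundary sides, and hence the total size of the coarse covers, is always

Õ( Mn / (k√(Mk)) ) = Õ( n√M / k^{3/2} ).

**Queries.** Given vertices u and v, choose a triangle at each. Identify all copies of each vertex, and run (T2) on the union of

1. all edges of the fine regions containing the two triangles,
2. the fine covers of the pieces containing the two triangles, and
3. the coarse covers of all other pieces.

No edge of this union underestimates a true distance. Conversely, use the fine division in the chosen pieces and the coarse division elsewhere. Split a shortest u–v path at the endpoints of cut edges. Each subpath lies in one region. It either joins two boundary vertices of that region or lies in a region included in item 1. The union therefore contains a u–v path of the true length.

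Items 1 and 2 have size Õ(k²), so a query takes Õ(k² + n√M / k^{3/2}) time. Choosing k = Θ((n√M)^{2/7}) balances the two terms, and this is compatible with k ≥ M when M ≤ n^{1/3}. ∎
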